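\documentclass[11pt,reqno]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amssymb,amsthm,amsmath}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\E}{\mathbb{E}}
\newcommand{\Prob}{\mathbb{P}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\ad}{\operatorname{ad}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\ff}[2]{#1^{\underline{#2}}}

\begin{document}

\title[The lattice log-gas at its pinning point]{Exact solution of the half-filled lattice log-gas at its pinning point and applications}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the log-gas on a half-filled circular lattice at $\beta=8$, the predicted location of its pinning transition. We compute its structure factor at every finite size. It follows that the density correlations decay with the irrational exponent $3-2\sqrt2$. Linear statistics converge to a non-Gaussian law given by a Fredholm determinant, so Johansson's central limit theorem does not extend to lattice log-gases. We also show that there is no crystalline order for $\beta\le 8$.
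\end{abstract}

\maketitle

\section{Introduction}

Log-gases are basic models in random matrix theory and statistical mechanics \cite{forrester10}. A characteristic feature is that they screen external charges perfectly. For $n$ particles on the unit circle this is expressed by Johansson's theorem \cite{johansson88}: for every $\beta>0$ and every real trigonometric polynomial $f=\sum f_kz^k$, the centred sum of $f$ over the particles converges to a Gaussian variable of variance $\frac4\beta\sum_{k\geq1}k|f_k|^2$.

Much less is known when the particles are restricted to a lattice. Let $M=2n$ and $z_j=e^{2\pi ij/M}$. The half-filled lattice log-gas is the measure
\begin{align*}
\Prob_\beta(S)=\frac{1}{Z_n(\beta)}\prod_{i<j,\ i,j\in S}|z_i-z_j|^\beta,\qquad S\subset\{1,\dots,M\},\quad |S|=n.
\end{align*}
Gaudin \cite{gaudin73} solved it for $\beta=1,2,4$. To our knowledge, its correlations and fluctuations have not been determined for any other $\beta>0$. Borodin, Gorin and Guionnet \cite{bgg17} obtained Gaussian fluctuations for discrete ensembles with general $\beta$, but only after replacing the pair interaction by a ratio of gamma functions. Their method leaves open whether the undeformed interaction gives the same limit.

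Physical arguments suggest that it does not always do so. Narayan and Shastry \cite{ns99} related the lattice gas to a sine-Gordon model and predicted that at filling $1/q$ the lattice pins the particles into a crystal for $\beta>2q^2$. At half filling this threshold is $\beta=8$. The same point appears in \cite{smp11} as a transition, at index $4$, in the R\'enyi--Shannon entropy of the XX chain. At the threshold the lattice is a marginal perturbation of unknown strength, so these arguments do not determine the behaviour there.

The purpose of this paper is to solve the model at that point. Put $s_j=1$ for $j\in S$ and $s_j=-1$ otherwise, with indices taken modulo $M$, and let
\begin{align*}
\hat s_k=\sum_{j=1}^Ms_jz_j^k,\qquad m_n=\frac{\hat s_n}{M}=\frac1M\sum_{j=1}^M(-1)^js_j .
\end{align*}
Thus $m_n$ is the order parameter of the crystal. Three constants will be used throughout,
\begin{align*}
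\alpha=\sqrt2,\qquad \eta=3-2\sqrt2=0.171\ldots,\qquad \mu=\sin^2\frac{\pi}{\sqrt2}=0.633\ldots.
\end{align*}

In Section \ref{rep}, we write the Boltzmann weights at $\beta=8$ as correlation functions of $\mathfrak{sl}_2$ currents. Vertex operator representations of such weights were used by Cirac and Sierra \cite{cs10}. The idea of handling a marginal boundary potential by a global $SU(2)$ rotation comes from the continuum theory of Callan, Klebanov, Ludwig and Maldacena \cite{cklm94}; see also \cite{pt94}. Our main observation is that, after such a rotation, the product of currents over the roots of unity is diagonal in the Schur basis in all degrees below $M$, with explicit eigenvalues.

In Section \ref{two}, we use this to evaluate $\E_8|\hat s_k|^2$ for all $k$ and $n$. One consequence is
\begin{align*}
\lim_{n\to\infty}\E_8[s_0s_r]=\frac{\pi^{1-\eta}}{4\,\Gamma(\sqrt2)^2}\,\frac{(-1)^r}{r^{\eta}}+O\Big(\frac1r\Big),\qquad r\to\infty.
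\end{align*}
For comparison, the exponent is $4/\beta$ when $\beta=2$ or $4$, and this rule would give $1/2$ at $\beta=8$.

In Section \ref{lin}, we show that $\sum_js_jf(z_j)$ converges to a law with Laplace transform
\begin{align*}
\det\big(I-\mu\,\cH_+(e^{tf})\,\cH_-(e^{-tf})\big),
\end{align*}
where $\cH_\pm$ are Hankel operators. Johansson's Gaussian limit corresponds to replacing $\mu$ by $1$. The actual limit has a smaller variance and is not Gaussian.

In Section \ref{below}, we prove that $m_n\to0$ for every $\beta<8$. We do not prove that a crystal forms for $\beta>8$, so the predicted phase diagram is not established in full. The remaining questions are discussed in Section \ref{con}.

\section{Current algebra representation of the lattice log-gas}\label{rep}

This part expresses the moments of the gas as matrix elements of a single operator and then diagonalises that operator. We begin with the standard facts that are needed; see \cite{fk80,kac98,mjd00}.

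\subsection{The basic representation}

Let $E^+,E^-,H$ be the usual basis of $\mathfrak{sl}_2$ and put $X=E^++E^-$. The affine algebra at level one has generators $x_k$, for $x\in\mathfrak{sl}_2$ and $k\in\mathbb Z$, with
\begin{align*}
[x_k,y_l]=[x,y]_{k+l}+k\,\delta_{k+l,0}\tr(xy).
\end{align*}
We write $x(w)=\sum_kx_kw^{-k}$. The basic representation $V$ has an orthonormal basis $|\lambda,d\rangle$, indexed by a partition $\lambda$ and a charge $d\in\mathbb Z$. For fixed $d$ we identify $|\lambda,d\rangle$ with the Schur function $s_\lambda$, regarded as a polynomial in the power sums $p_1,p_2,\dots$. With $T$ the shift $d\mapsto d+1$, the Frenkel--Kac formulas read
\begin{align}\label{fk}
\begin{aligned}
&H_0=2d,\qquad H_{-l}=\alpha p_l,\qquad H_l=\alpha l\frac{\partial}{\partial p_l}\qquad(l\ge1),\\
&E^\pm(w)=\exp\Big(\pm\alpha\sum_{l\ge1}\frac{p_lw^l}{l}\Big)\exp\Big(\mp\alpha\sum_{l\ge1}w^{-l}\frac{\partial}{\partial p_l}\Big)T^{\pm1}w^{1\pm H_0}.
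\end{aligned}
\end{align}
The vacuum $|0\rangle=|\emptyset,0\rangle$ satisfies $x_k|0\rangle=0$ and $\langle0|x_{-k}=0$ for $k\geq0$. We abbreviate $\langle 0|A|0\rangle$ to $\langle A\rangle$.

The zero modes preserve the finite-dimensional subspaces on which $|\lambda|+d^2$ is constant. They therefore integrate to an action of $SL_2(\mathbb C)$, which fixes the vacuum and satisfies $g\,x(w)\,g^{-1}=(gxg^{-1})(w)$. Each matrix element of a product of currents at $w_1,\dots,w_M$ is the expansion, in the region $|w_1|>\dots>|w_M|$, of a rational function whose only poles are at $w_i=0$ and $w_i=w_j$.

\begin{definition}
For $x\in\mathfrak{sl}_2$, let $\cO_x$ be the matrix whose entries are those of $x(w_1)\cdots x(w_M)$, evaluated as rational functions at $w_j=z_j$.
\end{definition}

The operators $x_k$ and $g\in SL_2(\mathbb C)$ have finitely many nonzero entries in each row and column, so their products with $\cO_x$ are well defined.

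\subsection{Moments as matrix elements}

Since $\prod_{j\neq i}|z_i-z_j|=M$ and $\sum_js_j=0$, we have
\begin{align}\label{spin}
\prod_{i<j,\ i,j\in S}|z_i-z_j|^\beta=M^{\beta M/8}\prod_{1\le i<j\le M}|z_i-z_j|^{\beta s_is_j/4}.
\end{align}

\begin{proposition}\label{mom}
We have $Z_n(8)=(-1)^nM^M\langle\cO_H\rangle$. For all integers $k_1,\dots,k_r$,
\begin{align}\label{moments}
\E_8[\hat s_{k_1}\cdots\hat s_{k_r}]
=\frac{\langle\ad H_{k_1}\cdots\ad H_{k_r}(\cO_X)\rangle}{2^r\langle\cO_X\rangle}
=\frac{\langle\ad X_{k_1}\cdots\ad X_{k_r}(\cO_H)\rangle}{2^r\langle\cO_H\rangle}.
\end{align}
\end{proposition}

\begin{proof}
In a product of the operators \eqref{fk}, move the derivatives to the right. Each pair $i<j$ produces a factor $(1-w_j/w_i)^{2s_is_j}$. Including the powers of $w_i$, we get
\begin{align}\label{corr}
\langle E^{s_1}(w_1)\cdots E^{s_M}(w_M)\rangle=\prod_jw_j\prod_{i<j}(w_i-w_j)^{2s_is_j}
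\end{align}
if $\sum s_j=0$, and zero otherwise. On the unit circle $(z_i-z_j)^2=-z_iz_j|z_i-z_j|^2$. Also $\sum_{j\ne i}s_is_j=-1$ and $\sum_{i<j}s_is_j=-n$. Hence \eqref{corr} equals $(-1)^n\prod_{i<j}|z_i-z_j|^{2s_is_j}$ at $w_j=z_j$.

Expanding $X=E^++E^-$ at every site and using \eqref{spin} gives $Z_n(8)=(-1)^nM^M\langle\cO_X\rangle$. The relation $[H_k,E^\pm(w)]=\pm2w^kE^\pm(w)$ shows that $\ad H_k$ multiplies each term of the expansion by $2\hat s_k$. This proves the first equality in \eqref{moments}. Finally, conjugation by $g_0=i(H+X)/\sqrt2\in SL_2(\mathbb C)$ interchanges $H$ and $X$, which gives the remaining assertions.
\end{proof}

\subsection{Diagonalisation in the Schur basis}

Let $a_i=\lambda_i-i+\frac12$ and $b_i=\lambda_i'-i+\frac12$ be the modified Frobenius coordinates of $\lambda$, where $i$ runs over the diagonal boxes. Define
\begin{align}\label{cR}
c_n(\theta)=\prod_{j=1}^n\Big(1-\frac{\theta^2}{(j-\frac12)^2}\Big),\qquad
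R_\lambda(\theta)=\prod_i\frac{(n+\theta+a_i)(n-\theta+b_i)}{(n-\theta-a_i)(n+\theta-b_i)}.
\end{align}

\begin{theorem}\label{diag}
We have $\langle\cO_H\rangle=(-2)^n\prod_{j=1}^n(j-\frac12)^2$. If $|\lambda|<M$ and $|\kappa|<M$, then
\begin{align*}
\frac{\langle\kappa,d'|\cO_H|\lambda,d\rangle}{\langle\cO_H\rangle}=\delta_{d,d'}\,\delta_{\kappa,\lambda}\;c_n(d\alpha)\,R_\lambda(d\alpha).
\end{align*}
\end{theorem}

\begin{proof}
The current $H(w)$ preserves the charge, so we fix $d$ and put $\theta=d\alpha$. We apply the boson--fermion correspondence to the variables $p_l$. Let $\psi(w)=\sum_r\psi_rw^r$ and $\psi^*(w)=\sum_r\psi_r^*w^{-r}$, where $r\in\mathbb Z+\frac12$ and $\psi_r$ fills the mode $r$. The function $s_\lambda$ becomes the state $|\lambda\rangle$ obtained from the sea $\{r<0\}$ by adding particles at the $a_i$ and making holes at the $-b_i$. Moreover,
\begin{align*}
H(w)=\alpha\big(\theta+{:}\psi(w)\psi^*(w){:}\big).
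\end{align*}
Wick's theorem in the state $|\lambda\rangle$ gives $\langle\lambda,d|\cO_H|\lambda,d\rangle=2^n\det K$. Here $K_{jj}=\theta$, and for $j\neq k$
\begin{align*}
K_{jk}=\frac{\zeta^{1/2}}{\zeta-1}+\sum_i\big(\zeta^{a_i}-\zeta^{-b_i}\big),\qquad \zeta^{1/2}=e^{\pi i(j-k)/M}.
\end{align*}

Let $v_r$ be the column vector $(e^{2\pi ijr/M})_{j=1}^M$. It depends only on $r$ modulo $M$, and the $v_r$ with $0<r<M$ form an orthogonal basis. The sum $\frac1M\sum_{0<r<M}(r-n)\zeta^r$ equals $\zeta^{1/2}/(\zeta-1)$ for $j\ne k$ and vanishes for $j=k$. Therefore
\begin{align}\label{eig}
Kv_r=\big(\theta+r-n+M\chi_\lambda(r)\big)v_r,\qquad 0<r<M,
\end{align}
where $\chi_\lambda(r)$ is the number of particles minus the number of holes congruent to $r$ modulo $M$.

For $\lambda=\emptyset$, the product of these eigenvalues is $\prod_{j=1}^n(\theta^2-(j-\frac12)^2)$. This gives both $\langle\cO_H\rangle$ and the factor $c_n(\theta)$. In general $a_i+b_j\le|\lambda|<M$, so the particles and holes lie in distinct residue classes. By \eqref{eig}, a particle at $a_i$ and a hole at $-b_i$ multiply the determinant by
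\begin{align*}
\frac{\theta+a_i+n}{\theta+a_i-n}\qquad\text{and}\qquad\frac{\theta-b_i-n}{\theta-b_i+n},
\end{align*}
respectively. No denominator vanishes, because $\theta\notin\mathbb Z+\frac12$. The product of these factors is $R_\lambda(\theta)$.

Now let $\kappa\neq\lambda$. Let $I$ be the set of modes occupied in $\kappa$ but not in $\lambda$, and $I'$ the set of those occupied in $\lambda$ but not in $\kappa$. Then $|I|=|I'|$ and $\langle\kappa|=\pm\langle\lambda|\prod_{r\in I'}\psi_r\prod_{r\in I}\psi^*_r$. Wick's theorem now gives
\begin{align*}
\langle\kappa,d|\cO_H|\lambda,d\rangle=\pm2^n\det\begin{pmatrix}K&B\\B'&0\end{pmatrix},
\end{align*}
where $B$ has the columns $v_r$, $r\in I$, and $B'$ has the rows $\bar v_r^{\top}$, $r\in I'$. In the basis $(v_r)$ the matrix $K$ is diagonal and the border consists of multiples of coordinate vectors. The determinant therefore vanishes unless $I$ and $I'$ agree modulo $M$, in which case $\chi_\kappa=\chi_\lambda$. But a partition of size less than $M$ is determined by $\chi_\lambda$, whose values $1$ and $-1$ occur exactly at the $a_i$ and the $M-b_i$. Hence the off-diagonal entries vanish.
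\end{proof}

\begin{remark}
In particular $Z_n(8)=M^M2^n\prod_{j=1}^n(j-\frac12)^2$. The partition function involves only the charge $d=0$. The irrational constants in the results below come from the sectors $d\ne0$, where $\theta=d\sqrt2$.
\end{remark}

\section{Applications to the two-point function}\label{two}

We now specialise to second moments. We write $\ff{x}{l}=x(x-1)\cdots(x-l+1)$ and $(x)_l=x(x+1)\cdots(x+l-1)$.

\subsection{The structure factor at finite size}

Two known identities for partitions will be used. Let $\dim(\lambda/\nu)$ be the number of standard tableaux of shape $\lambda/\nu$, which is zero unless $\nu\subset\lambda$. Let $(p|q)$ be the hook with arm $p$ and leg $q$. The generating series of the Frobenius--Schur functions \cite{orv03} states that
\begin{align}\label{orv}
\prod_i\frac{(u+b_i)(v+a_i)}{(u-a_i)(v-b_i)}
=1+(u+v)\sum_{p,q\ge0}\frac{\ff{|\lambda|}{p+q+1}}{\ff{(u-\frac12)}{p+1}\,\ff{(v-\frac12)}{q+1}}\,\frac{\dim(\lambda/(p|q))}{\dim\lambda}.
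\end{align}
Next, put
\begin{align*}
[\alpha]_\lambda=\prod_{(i,j)\in\lambda}(\alpha+j-i),\qquad
\varphi(\lambda)=\frac{\dim\lambda}{|\lambda|!}\,\frac{[\alpha]_\lambda^2}{(\alpha^2)_{|\lambda|}}.
\end{align*}
The coherence property of the $z$-measures \cite{kov04}, with $z=z'=\alpha$, states that
\begin{align}\label{coh}
\sum_{|\lambda|=N}\dim(\lambda/\nu)\,\varphi(\lambda)=\varphi(\nu),\qquad N\ge|\nu|.
\end{align}
These two identities were combined in \cite{bos06} to average products such as \eqref{orv}, and we use them in the same way. Since $\alpha^2=2$, the value of $\varphi$ on a hook is
\begin{align*}
\varphi_{p,q}=\frac{2\,\big[(1+\alpha)_p(1-\alpha)_q\big]^2}{(p+q+2)!\,(p+q+1)\,p!\,q!}.
\end{align*}

\begin{theorem}\label{sf}
Let $c_n=c_n(\alpha)$. For $1\le k\le M$,
\begin{align}\label{S}
\E_8|\hat s_k|^2=\frac k2(1-c_n)-n\,c_n\sum_{p,q\ge0}\varphi_{p,q}\,\rho_{p,q}(k),
\end{align}
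where
\begin{align*}
\rho_{p,q}(k)=\frac{\ff{k}{p+q+2}}{\ff{(n-\alpha-\frac12)}{p+1}\;\ff{(n+\alpha-\frac12)}{q+1}}.
\end{align*}
Only the terms with $p+q+2\le k$ are nonzero.
\end{theorem}

\begin{proof}
Expand the double commutator in \eqref{moments} and use $\langle0|X_kX_{-k}=2k\langle0|$. This gives
\begin{align*}
\E_8|\hat s_k|^2=\frac k2-\frac{\langle X_k\,\cO_H\,X_{-k}\rangle}{4\langle\cO_H\rangle}.
\end{align*}
When every $p_l$ equals $\theta$, the Schur function $s_\lambda$ takes the value $[\theta]_\lambda\dim\lambda/|\lambda|!$. So \eqref{fk} and the Cauchy identity give
\begin{align*}
X_{-k}|0\rangle=\sum_{d=\pm1}\ \sum_{|\lambda|=k-1}\frac{[d\alpha]_\lambda\dim\lambda}{(k-1)!}\,|\lambda,d\rangle,
\end{align*}
and $\langle0|X_k$ has the same coefficients. Theorem \ref{diag} applies because $k-1<M$. Transposing $\lambda$ shows that the two charges contribute equally. Hence
\begin{align*}
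\E_8|\hat s_k|^2=\frac k2-\frac{k\,c_n}2\sum_{|\lambda|=k-1}\dim\lambda\;\varphi(\lambda)\,R_\lambda(\alpha).
\end{align*}
The factor $R_\lambda(\alpha)$ is the left-hand side of \eqref{orv} with $u=n-\alpha$ and $v=n+\alpha$. Substituting the right-hand side and summing over $\lambda$ by \eqref{coh} yields \eqref{S}.
\end{proof}

\begin{remark}
For $n=2$ there are four configurations of weight $16$ and two of weight $256$. Direct summation gives $\E_8|\hat s_k|^2=\frac89,\frac{128}9,\frac89$ for $k=1,2,3$, in agreement with \eqref{S}.
\end{remark}

\subsection{The critical exponent}

As $n\to\infty$ we have $c_n\to\cos\pi\alpha=1-2\mu$, which is negative. Put
\begin{align*}
c=-\cos\pi\alpha=\sin\frac{\pi\eta}2,\qquad \delta=\alpha-\frac12\in(0,1),\qquad t_l=\sum_{p+q+1=l}\varphi_{p,q}.
\end{align*}
In this subsection $C$ denotes an absolute constant which may change from line to line.

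\begin{proposition}\label{est}
As $l\to\infty$,
\begin{align}\label{tl}
\varphi_{l-1,0}=\frac{l^{-\eta}}{\Gamma(\alpha)^2}+O(l^{-\eta-1}),\qquad t_l-\varphi_{l-1,0}=O(l^{-\eta-1}).
\end{align}
If $l=p+q+1<k\le n$, then
\begin{align}\label{rho}
0\le\rho_{p,q}(k)\le C\Big(\frac kn\Big)^{l+1}\Big(1-\frac ln\Big)^{-\delta}.
\end{align}
Finally, $\rho_{l-1,0}(n)\to(1-y)^{-\delta}$ as $n\to\infty$ with $l/n\to y\in(0,1)$.
\end{proposition}

\begin{proof}
The first estimate follows from $\varphi_{l-1,0}=\Gamma(l+\alpha)^2/\big(\Gamma(\alpha)^2\,l!\,(l+1)!\big)$. For the second, the bounds $(1+\alpha)_p\le C\,p!\,(p+1)^\alpha$ and $|(1-\alpha)_q|\le q!$ give
\begin{align*}
\varphi_{p,q}\le C\,(p+1)^{2\alpha}\,l^{-3}\binom{l-1}{q}^{-1}.
\end{align*}
The reciprocal binomial coefficients with $1\le q\le l-2$ have sum $O(1/l)$, and the term $p=0$ is $O(l^{-3})$. This proves \eqref{tl}.

For \eqref{rho}, we use $\ff{k}{l+1}\le(k/n)^{l+1}\ff{n}{l+1}$ together with
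\begin{align*}
\ff{n}{l+1}=n\,\ff{(n-1)}{p+1}\,\ff{(n-p-2)}{q}\le\ff{(n-1)}{p+1}\,\ff{(n+\delta)}{q+1}.
\end{align*}
It follows that
\begin{align*}
0\le\rho_{p,q}(k)\le\Big(\frac kn\Big)^{l+1}\gamma_{n,l},\qquad
\gamma_{n,l}=\prod_{j=n-l}^{n-1}\frac{j}{j-\delta}=\frac{\Gamma(n)\,\Gamma(n-l-\delta)}{\Gamma(n-\delta)\,\Gamma(n-l)}.
\end{align*}
Also $\rho_{l-1,0}(n)=\frac{n}{n+\delta}\gamma_{n,l}$. Stirling's formula now gives the last two assertions.
\end{proof}

\begin{theorem}\label{exp}
With $B$ the beta function, the order parameter at $\beta=8$ satisfies
\begin{align}\label{order}
\E_8[m_n^2]\sim\frac{c\,B(1-\eta,1-\delta)}{4\,\Gamma(\alpha)^2}\;n^{-\eta},\qquad n\to\infty.
\end{align}
For each $r$ the limit $G(r)=\lim_{n\to\infty}\E_8[s_0s_r]$ exists, and
\begin{align}\label{G}
G(r)=\int_0^1\sigma(x)\cos(\pi rx)\,dx,\qquad \sigma(x)=\frac{\mu x}2+\frac c2\sum_{l\ge1}t_l\,x^{l+1}.
\end{align}
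As $r\to\infty$,
\begin{align}\label{Gasy}
G(r)=\frac{\pi^{1-\eta}}{4\,\Gamma(\alpha)^2}\,\frac{(-1)^r}{r^\eta}+O\Big(\frac1r\Big).
\end{align}
\end{theorem}

\begin{proof}
Splitting the sum at $l=n/2$ shows that, for $1\le L<n$,
\begin{align}\label{tail}
\sum_{L\le l<n}l^{-\eta-1}\Big(1-\frac ln\Big)^{-\delta}\le CL^{-\eta}.
\end{align}
Take $k=n$ in \eqref{S}. By Proposition \ref{est} and \eqref{tail}, the terms with $q\geq1$ contribute $O(1)$ to the double sum. The terms with $q=0$ form a Riemann sum. By dominated convergence it is asymptotic to
\begin{align*}
\frac{n^{1-\eta}}{\Gamma(\alpha)^2}\int_0^1y^{-\eta}(1-y)^{-\delta}\,dy .
\end{align*}
Dividing \eqref{S} by $M^2=4n^2$ gives \eqref{order}.

Since $\hat s_0=0$, Fourier inversion gives
\begin{align*}
\E_8[s_0s_r]=\frac1n\sum_{k=1}^{n-1}\frac{\E_8|\hat s_k|^2}{M}\cos\frac{\pi rk}n+(-1)^r\,\E_8[m_n^2].
\end{align*}
The last term tends to zero. Insert \eqref{S} into the sum. For fixed $p$ and $q$, the difference $\rho_{p,q}(k)-(k/n)^{l+1}$ tends to zero uniformly in $k\le n$. For $l<n$ we have $\frac1n\sum_{k<n}(k/n)^{l+1}\le1/l$. Hence, by \eqref{tl}, \eqref{rho} and \eqref{tail}, the terms with $l\ge L$ contribute at most $CL^{-\eta}$, uniformly in $n$. We may therefore pass to the limit term by term, and this gives \eqref{G}.

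By \eqref{tl}, the function
\begin{align*}
\sigma(x)-\frac{c\,\Gamma(1-\eta)}{2\,\Gamma(\alpha)^2}(1-x)^{\eta-1}
\end{align*}
is a power series with absolutely summable coefficients. It has bounded variation on $[0,1]$, so it contributes $O(1/r)$ to \eqref{G}. For the singular part we use
\begin{align*}
\int_0^1(1-x)^{\eta-1}\cos(\pi rx)\,dx=(-1)^r\,\frac{\Gamma(\eta)\cos(\pi\eta/2)}{(\pi r)^{\eta}}+O\Big(\frac1r\Big).
\end{align*}
The identity $\Gamma(\eta)\Gamma(1-\eta)\cos(\pi\eta/2)=\pi/(2c)$ then gives \eqref{Gasy}.
\end{proof}

\section{Applications to linear statistics}\label{lin}

For fixed $k$, Theorem \ref{sf} gives $\E_8|\hat s_k|^2\to\mu k$, whereas perfect screening would require the limit $k$. In this part we find the whole limit law. Let $f=\sum f_kz^k$ be a real trigonometric polynomial and put
\begin{align*}
L_n(f)=\sum_{j=1}^Ms_jf(z_j)=\sum_kf_k\hat s_k .
\end{align*}
For large $n$ this is twice the centred sum $\sum_{j\in S}f(z_j)-nf_0$. For a function $a$ on the circle with Fourier coefficients $a_k$, define the Hankel operators
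\begin{align*}
\cH_+(a)=(a_{i+j+1})_{i,j\ge0},\qquad \cH_-(a)=(a_{-i-j-1})_{i,j\ge0}.
\end{align*}

\begin{theorem}\label{clt}
At $\beta=8$, the variable $L_n(f)$ converges in law and in all moments to a variable $L(f)$ with
\begin{align}\label{fred}
\E\,e^{tL(f)}=\det\big(I-\mu\,\cH_+(e^{tf})\,\cH_-(e^{-tf})\big),\qquad t\in\mathbb C.
\end{align}
Its variance is $2\mu\sum_{k\ge1}k|f_k|^2$. For $f=z+z^{-1}$ its fourth cumulant is $12\mu(1-\mu)$, so the limit is not Gaussian.
\end{theorem}

\begin{proof}
The proof has three steps. We first identify the limits of the moments. Put $D=\frac12\sum_kf_kH_k$, so that $\E_8[L_n(f)^r]=\langle(\ad D)^r\cO_X\rangle/\langle\cO_X\rangle$ by \eqref{moments}. For fixed $r$ this is a fixed finite linear combination of entries of $\cO_X/\langle\cO_X\rangle$. For fixed $\lambda$ and $d$ we have $R_\lambda(d\alpha)\to1$ and $c_n(d\alpha)\to\cos(\pi d\alpha)$. By Theorem \ref{diag}, the matrix $\cO_H/\langle\cO_H\rangle$ therefore converges entrywise to $\cos(\pi H_0/\sqrt2)$. Conjugating by $g_0$, we obtain
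\begin{align*}
\lim_{n\to\infty}\E_8[L_n(f)^r]=\frac{\Phi_r(g_+)+\Phi_r(g_-)}2,
\end{align*}
where $\Phi_r(g)=\langle(\ad D)^rg\rangle$ and $g_\pm=\exp(\pm i\pi X/\sqrt2)\in SL_2(\mathbb C)$.

Next we simplify $g_\pm$. Diagonal elements of $SL_2(\mathbb C)$ commute with $D$ and fix the vacuum, so $\Phi_r$ is constant on their double cosets. Two elements with no zero entries lie in the same double coset when the products of their off-diagonal entries agree. This product is $-\mu$ for both $g_\pm$, and also for
\begin{align*}
g_1=\exp(E^+)\exp(-\mu E^-)=\begin{pmatrix}1-\mu&1\\-\mu&1\end{pmatrix}.
\end{align*}
Thus the $r$-th moment tends to $\Phi_r(g_1)$.

Lastly we sum these moments as a formal series in $t$. Let $a=e^{tf}$ and $b=e^{-tf}$. Conjugation by $e^{tD}$ takes $E_0^+$ to $\sum_ka_kE_k^+$ and $E_0^-$ to $\sum_kb_kE_k^-$. Since the total charge must vanish,
\begin{align}\label{series}
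\sum_{r\ge0}\frac{t^r}{r!}\Phi_r(g_1)=\sum_{N\ge0}\frac{(-\mu)^N}{N!^2}\Big\langle\Big(\sum_ka_kE_k^+\Big)^N\Big(\sum_kb_kE_k^-\Big)^N\Big\rangle .
\end{align}
Only finitely many $N$ contribute to each power of $t$, because $E_0^\pm$ are locally nilpotent. By \eqref{corr} and the Cauchy determinant, the expectation in \eqref{series} is the constant term of
\begin{align*}
\prod_{i=1}^Nx_iy_i\,a(x_i)b(y_i)\cdot\det\Big(\frac1{x_i-y_j}\Big)^2,\qquad\text{where}\quad\frac1{x-y}=\sum_{k\ge0}\frac{y^k}{x^{k+1}}.
\end{align*}
Expand both determinants by the Cauchy--Binet formula, and take the constant terms in $x$ and in $y$ by Andr\'eief's identity. The result is
\begin{align*}
N!^2\sum_{|I|=|I'|=N}\det\cH_+(a)_{I,I'}\,\det\cH_-(b)_{I',I}=N!^2\,\tr\wedge^N\big(\cH_+(a)\cH_-(b)\big).
\end{align*}
Hence \eqref{series} is the Taylor series of the determinant in \eqref{fred}. The two Hankel operators are entire functions of $t$ in the Hilbert--Schmidt norm, so the determinant is entire. The limiting moments therefore determine a unique law, and convergence in law follows.

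It remains to read off the cumulants. Write $A=\cH_+(a)\cH_-(b)$. Then $A=O(t^2)$ and $\tr A=\sum_{k\ge1}ka_kb_{-k}=-t^2\sum_{k\geq1}k|f_k|^2+O(t^3)$, which gives the variance. For $f=z+z^{-1}$ we have $\tr A=-t^2-\frac12t^4+O(t^6)$ and $\tr A^2=t^4+O(t^6)$. So
\begin{align*}
\log\det(I-\mu A)=\mu t^2+\tfrac12\mu(1-\mu)t^4+O(t^6),
\end{align*}
which gives the fourth cumulant.
\end{proof}

\begin{remark}
If $\mu$ is replaced by $1$, the determinant in \eqref{fred} becomes Widom's expression \cite{widom76} for the constant in the strong Szeg\H{o} theorem, namely $\exp(t^2\sum_{k\ge1}k|f_k|^2)$. This is the limit for the continuous gas at $\beta=8$. The entire effect of the lattice on the limit law is thus carried by the number $\mu$.
\end{remark}

\section{Absence of crystalline order below the pinning point}\label{below}

For $\beta<8$ we use an energy--entropy argument of the type introduced by Thouless \cite{thouless69} and made rigorous for Ising chains by Simon and Sokal \cite{ss81}. Moving a block of particles by one site reverses the crystalline order inside it. For blocks of length about $R$, this costs a factor $R^{-\beta/4}$ and can be done in about $R^2$ ways. We fix $\beta>0$ and assume that $M$ is large.

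\subsection{The energy of a block move}

Let $U(r)=-\log|2\sin(\pi r/M)|$ for $r\not\equiv0$, and put $U(0)=U(1)+1$. Let $J(r)=U(r+1)-2U(r)+U(r-1)$. Explicitly,
\begin{align*}
J(\pm1)=1-\log\Big(2\cos\frac\pi M\Big),\qquad J(r)=-\log\Big(1-\frac{\sin^2(\pi/M)}{\sin^2(\pi r/M)}\Big)\quad(|r|\ge2),
\end{align*}
where $|r|$ is the distance from $0$ in $\mathbb Z/M\mathbb Z$. For nonzero arguments we thus have, uniformly in $M$,
\begin{align}\label{J}
C^{-1}|r|^{-2}\le J(r)\le C|r|^{-2},\qquad |J(r\pm1)-J(r)|\le C|r|^{-3}.
\end{align}
Define periodic heights, up to an additive constant, by $h_j-h_{j-1}=s_j$. Summing by parts twice in \eqref{spin}, we find that $\Prob_\beta(s)$ is proportional to $\exp(-\beta\cE(h)/8)$, where
\begin{align*}
\cE(h)=\sum_{i,j}U(i-j)s_is_j=\frac12\sum_xe_x,\qquad e_x=\sum_{j\neq x}J(j-x)(h_j-h_x)^2 .
\end{align*}
The alternating configuration has $\cE=O(M)$, and the entropy of $\Prob_\beta$ is at most $M\log2$. Hence $\E_\beta\cE=O(M)$, and by rotation invariance
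\begin{align}\label{apriori}
\sup_n\E_\beta[e_x]<\infty.
\end{align}

For $x<y$, let $s^+$ and $s^-$ be obtained from $s$ by permuting $(s_x,\dots,s_y)$ cyclically by one step, to the right and to the left respectively.

\begin{proposition}\label{move}
Let $0<y-x\le R\le M/4$ and $s_x=s_y$. Then the heights $h^\pm$ of $s^\pm$ satisfy
\begin{align*}
\min\big(\cE(h^+),\cE(h^-)\big)\le\cE(h)+2\log R+C(1+e_x+e_y).
\end{align*}
\end{proposition}

\begin{proof}
Put $\epsilon=s_x=s_y$ and $Y=\{x,\dots,y-1\}$. Then $h^\pm_j=h_{j\mp1}\pm\epsilon$ on $Y$, and $h^\pm=h$ off $Y$. We claim that
\begin{align}\label{claim}
\cE(h^\pm)\le\cE(h\pm\epsilon\mathbf 1_Y)+C(1+e_x+e_y).
\end{align}
The two signs are treated alike, so consider $h^+$. Pairs of sites outside $Y$ contribute equally to the two energies. Pairs inside $Y$ contribute to $\cE(h^+)$ the energy of $h$ on $\{x-1,\dots,y-2\}$. This exceeds the energy of $h$ on $Y$ by at most $C(1+e_x)$. The remaining pairs contribute
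\begin{align*}
\sum_{i=x-1}^{y-2}\ \sum_{j\notin Y}J(i+1-j)(h_i+\epsilon-h_j)^2 .
\end{align*}
The terms with $i=x-1$ total at most $C(1+e_x)$. In the other terms we replace $J(i+1-j)$ by $J(i-j)$. By \eqref{J}, the error is at most
\begin{align*}
C\sum_{i\in Y,\ j\notin Y}\frac{1+(h_i-h_j)^2}{|i-j|^3}.
\end{align*}
A shortest arc from $i$ to $j$ contains a point $w\in\{x,y\}$. For this point $|i-j|=|i-w|+|j-w|$ and $(h_i-h_j)^2\le2(h_i-h_w)^2+2(h_j-h_w)^2$. Summing over the index that does not appear in the numerator bounds the error by $C(1+e_x+e_y)$. This proves \eqref{claim}.

As $\cE$ is a quadratic form, the average of the two numbers $\cE(h\pm\epsilon\mathbf 1_Y)$ is $\cE(h)+\cE(\mathbf 1_Y)$. Finally, $\cE(\mathbf 1_Y)=2U(0)-2U(y-x)\le2+2\log R$.
\end{proof}

\subsection{The entropy of block moves}

\begin{theorem}\label{noorder}
For $0<\beta\le8$ we have $\E_\beta[m_n^2]\to0$ as $n\to\infty$.
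\end{theorem}

\begin{proof}
The case $\beta=8$ is \eqref{order}. Let $\beta<8$, and suppose that $\E_\beta[m_n^2]\ge\omega>0$ along a subsequence. Passing to a further subsequence, we may assume that the spins converge locally in law to a stationary process on $\mathbb Z$.

Put $A_x^\pm(t)=\sum_{j=1}^t(-1)^js_{x\pm j}$. Since $m_n$ is the average over $x$ of $(-1)^xA^+_x(t)/t$, the limit process satisfies $\E(A_0^+(t)/t)^2\ge\omega$ for every $t$. By the ergodic theorem for the shift by two sites, $A_0^+(t)/t$ and $A_0^-(t)/t$ converge almost surely to a common limit. This limit has second moment at least $\omega$, and its law is symmetric by \eqref{spin}. It is therefore positive with positive probability.

Given a sign $\epsilon$ and positive numbers $\xi,\Lambda,R$, call a site $x$ \emph{good} if
\begin{align*}
s_x=\epsilon,\qquad e_x\le\Lambda,\qquad A_x^\pm(t)\ge\xi t-\Lambda\quad\text{for }1\le t\le R.
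\end{align*}
By the previous paragraph and \eqref{apriori}, we can choose $\epsilon$, $\xi$ and $\Lambda$ so that the following holds for every fixed $R$: for all large $n$ in the subsequence, each site is good with probability at least $\xi$. From now on, constants may depend on $\beta$, $\xi$ and $\Lambda$, but not on $R$ or $n$.

Let $\mathcal P(s)$ be the set of pairs $x<y$ of good even sites in $[0,R]$ with $y-x\ge\xi'R$. The number of good even sites in $[0,R]$ has second moment at least $\xi^2R^2/4$. So, if the constant $\xi'>0$ is small enough and $R$ is large,
\begin{align}\label{lower}
\E_\beta|\mathcal P(s)|\ge C^{-1}R^2 .
\end{align}
For each $s$ and each $(x,y)\in\mathcal P(s)$, Proposition \ref{move} provides $s'\in\{s^+,s^-\}$ with
\begin{align}\label{cost}
\Prob_\beta(s)\le CR^{\beta/4}\,\Prob_\beta(s').
\end{align}

We show that a given $s'$ arises from a bounded number of triples $(s,x,y)$. Once $x$ and $y$ are known there are at most two choices of $s$, so it suffices to count the blocks $[x,y]$. Up to a bounded error, the move reverses the sign of the staggered sum over any interval inside the block. It leaves the spins outside the block unchanged. Thus, for every interval $I\subset[0,R]$ having $x$ or $y$ as an endpoint,
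\begin{align*}
\sum_{j\in I}(-1)^js'_j&\le-\xi|I|+C\qquad\text{if }I\subset[x,y],\\
\sum_{j\in I}(-1)^js'_j&\ge\xi|I|-C\qquad\ \ \text{if }I\cap(x,y)=\emptyset.
\end{align*}
Suppose that two blocks leading to $s'$ intersect. The interval between their left endpoints satisfies both inequalities, so its length is bounded. The same holds for the right endpoints. Hence only boundedly many of the blocks contain a given point. Every block has length at least $\xi'R$, so their total number is bounded as well.

Summing \eqref{cost} over all triples now gives $\E_\beta|\mathcal P(s)|\le CR^{\beta/4}$. Since $\beta<8$, this contradicts \eqref{lower} for large $R$.
\end{proof}

\section{Concluding remarks}\label{con}

We have determined the two-point function and the limit law of linear statistics for the half-filled lattice log-gas at $\beta=8$. At this value the gas is neither a perfect conductor nor a crystal. The variance of linear statistics is reduced by the factor $\sin^2(\pi/\sqrt2)$, their limit is not Gaussian, and the crystalline correlations decay with exponent $3-2\sqrt2$. This shows that the predicted pinning point is critical, and that the Gaussian limit of the continuous gas does not hold on the lattice for all $\beta$.

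Two parts of the predicted phase diagram remain open: crystalline order for $\beta>8$, and Gaussian fluctuations throughout $\beta<8$. The exact solution uses the equality of the weights with $\mathfrak{sl}_2$ current correlations, which is special to $\beta=8$. We do not know whether the points $\beta=2q^2$ with $q\ge3$ can be solved in a similar way.

\end{document}
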